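\documentclass{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}{Example}
\numberwithin{equation}{section}
\def\x{\mathbf{x}}
\def\y{\mathbf{y}}
\def\a{\mathbf{a}}
\def\b{\mathbf{b}}
\def\K{\mathbf{K}}
\def\Z{\mathbf{Z}}
\def\X{\mathbf{X}}
\def\Y{\mathbf{Y}}
\def\M{\mathbf{M}}
\def\B{\mathbf{B}}
\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\PP{\mathcal{P}}
\def\cc{\mathcal{C}}
\def\eps{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\arccosh}{arccosh}
\DeclareMathOperator{\artanh}{artanh}

\begin{document}

\title[Optimal measures and meshes on closed sets]{Optimal reference measures and optimal meshes for polynomial optimization on arbitrary closed sets}
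\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lasserre's upper bounds on the minimum of a polynomial $f$ over a closed set $\K\subseteq\R^n$ are built from the moments of a reference measure with support $\K$. We determine the best rate that the choice of this measure can guarantee, with no regularity assumption on $\K$. Every compact set carries a measure for which the error at level $r$ is at most $(20nd/r)^2$ times the range of $f$, for all $r$, all $d$ and all $f$ of degree $d$. On the ball no measure does better, up to an absolute constant. Every closed set carries a measure for which the error is $O(1/r^2)$ whenever the minimum is attained. The main step is to prove that \emph{every} compact set admits optimal polynomial meshes. In fact $1+\eps$ times as many points as the dimension of the polynomial space control the uniform norm, up to a factor that depends only on $n$ and $\eps$. The existence of optimal meshes was known for convex bodies, where it had been conjectured by Kro\'o, and for other regular classes of sets. Our results come from a doubling inequality for Christoffel functions, which we enforce on an arbitrary set by a finite greedy procedure.
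\end{abstract}

\keywords{closed sets; nonnegative polynomials; moments; Christoffel function; optimal polynomial meshes; convergence rates}
\subjclass[2020]{90C23, 41A17, 41A63, 42C05}

\maketitle

\section{Introduction}

Let $\K\subseteq\R^n$ be closed and let $f$ be a polynomial with infimum $f^*$ on $\K$. Lasserre \cite{las} showed that nonnegativity of $f$ on $\K$ can be read from the moments of one measure $\mu$ with $\supp\mu=\K$, provided that $\mu$ decays fast enough at infinity. This gives spectrahedra that decrease to the cone of polynomials nonnegative on $\K$. It also gives upper bounds $\lambda_r\downarrow f^*$, each of which is a generalized eigenvalue. The set $\K$ is arbitrary in this theory, and \cite{las} leaves open how the speed of convergence depends on $\mu$.

The rates obtained since then concern a classical measure on a set with some regularity. The error $\lambda_r-f^*$ is $O(1/\sqrt r)$ under an interior volume condition \cite{dkls} and $O(1/r)$ on convex bodies \cite{dkl18}. It is $O(1/r^2)$ on the box, the sphere, the ball, the simplex and round convex bodies \cite{dkl20,dkl22,sl22}. It is $O(\log^2r/r^2)$ on all convex bodies and on compact semi-algebraic sets with dense interior \cite{sl21,sl22}. See \cite{survey} for a survey, and \cite{gkk} for the Gaussian measure on $\R^n$. Optimal rates for the companion hierarchy of \emph{lower} bounds on semi-algebraic sets were recently announced in \cite{blom}.

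The question is tied to a problem in approximation theory. Finite sets $\X_r\subseteq\K$ form an \emph{admissible mesh} \cite{cl} of a compact set $\K$ if their size grows polynomially in $r$ and
\[\max_{\K}|p|\,\leq\,C\,\max_{\X_r}|p|\qquad\mbox{for all $p$ of degree at most $r$,}\]
with $C$ independent of $r$. The mesh is \emph{optimal} if $|\X_r|=O(r^n)$. Kro\'o \cite{kroo11} conjectured that convex bodies have optimal meshes. He proved this in the plane \cite{kroo19}, and Dai and Prymak \cite{dp} proved it in all dimensions. For a general compact set, Bloom, Bos, Calvi and Levenberg \cite{bbcl} obtained meshes with $O((r\log r)^n)$ points. To our knowledge it has remained open whether the logarithm can be removed. The two questions are linked because $\lambda_r$ is at least the minimum of $f$ over the nodes of a positive cubature rule for $\mu$ of high enough degree \cite{mpsv}.
\\

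\noindent
{\bf Contribution:} We answer both questions for arbitrary sets.

(a) Every compact set $\K\subset\R^n$ has optimal meshes, with constants that do not depend on $\K$ (Theorem \ref{th-mesh}). One may even take only $1+\eps$ times the number of points that a dimension count requires (Theorem \ref{th-min}). The tool is Theorem \ref{th-doubling}: by adding finitely many atoms to a measure, one can make its Christoffel functions of degrees $k$ and $2k$ agree within a factor $2^n$ at \emph{every} point of $\K$.

(b) Every compact set $\K\subset\R^n$ carries a probability measure with support $\K$ such that
\[\lambda_r-f^*\,\leq\,\Big(\frac{20\,n\,d}{r}\Big)^2\,\Big(\max_\K f-\min_\K f\Big)\]
for all $r,d\geq1$ and all $f$ of degree at most $d$ (Theorem \ref{th-compact}). The joint dependence on $n$, $d$ and $r$ cannot be improved (Theorem \ref{th-lower}). On every closed set, bounded or not, a suitable measure gives $\lambda_r-f^*=O(1/r^2)$ for each $f$ that attains its minimum, and the spectrahedra of \cite{las} converge at the same rate (Theorem \ref{th-closed}).

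Several ingredients come from earlier work. The passage from bounds on Christoffel functions to meshes, through Tchakaloff's theorem, is due to Bos and Vianello \cite{bv} and Prymak \cite{prymak}, who verified such bounds for specific measures on specific sets. Chebyshev polynomials and spectral sparsification are used as in Barvinok \cite{barvinok}, and densities that are polynomials in $f$ as in \cite{sl21}. Our greedy procedure extends Wynn's algorithm \cite{wynn} for the optimal designs of Kiefer and Wolfowitz \cite{kw}. The new idea is to run it on a \emph{difference} of two log-determinants of moment matrices. This difference is bounded above for a purely combinatorial reason, so the geometry of $\K$ never enters.

\section{Notation, definitions and preliminary results}

Let $\R[\x]_r$ be the space of polynomials of degree at most $r$ in $\x=(x_1,\ldots,x_n)$, and let $N_r=\binom{n+r}{n}$ be its dimension. We write $\|\x\|$ for the Euclidean norm, $\B(\a,\rho)$ for the closed ball, and $\langle\x\rangle:=\max(1,|x_1|,\ldots,|x_n|)$. For a nonempty set $\Z\subseteq\R^n$ put $\|f\|_\Z:=\sup_\Z|f|$ and $\osc_\Z f:=\sup_\Z f-\inf_\Z f$. The space of restrictions to $\Z$ of polynomials in $\R[\x]_r$ is denoted by $\PP_r$, and its dimension by $h(r)\leq N_r$. All measures are positive Borel measures with finite moments.

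\subsection*{Localizing matrix}
Let $\mu$ have support $\K$ and moment sequence $\y$. The localizing matrix $\M_r(f\,\y)$ has entries $\int f\,\x^{\alpha+\beta}d\mu$, for $|\alpha|,|\beta|\leq r$. The upper bound of level $r$ in \cite{las} is
\begin{equation}\label{lambda}
\begin{split}
\lambda_r=\lambda_r(f)&:=\sup\{\lambda:\ \M_r((f-\lambda)\,\y)\succeq0\}\\
&\phantom{:}=\min\Big\{\int fq^2d\mu:\ q\in\R[\x]_r,\ \int q^2d\mu=1\Big\}.
\end{split}
\end{equation}
It is nonincreasing in $r$ and lies between $\inf_\K f$ and $\sup_\K f$. The spectrahedron $\cc_d^r(\K):=\{f\in\R[\x]_d:\M_r(f\,\y)\succeq0\}$ contains the cone $\cc_d(\K)$ of polynomials in $\R[\x]_d$ that are nonnegative on $\K$.

\subsection*{Christoffel--Darboux kernel}
Let $\mu$ be concentrated on a Borel set $\Z$. We call $\mu$ \emph{$m$-nondegenerate} if $\int p^2d\mu>0$ for all nonzero $p\in\PP_m$. A measure with support equal to $\Z$ has this property for all $m$. There are also finitely supported examples: choose $h(m)$ points of $\Z$ whose evaluations form a basis of the dual of $\PP_m$.

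For such $\mu$ and $r\leq m$, let $(p_i)$ be an orthonormal basis of $\PP_r$ in $L^2(\mu)$. Put $\kappa_r(\a,\x):=\sum_ip_i(\a)p_i(\x)$ and $\kappa_r(\a):=\kappa_r(\a,\a)$. Then $1/\kappa_r$ is the Christoffel function, and for $\a\in\Z$,
\begin{equation}\label{extremal}
\kappa_r(\a)=\max_{0\neq p\in\PP_r}\frac{p(\a)^2}{\int p^2d\mu}\,\geq\,\frac1{\mu(\Z)},\qquad \int\kappa_r\,d\mu=h(r).
\end{equation}

\begin{lem}\label{lem-local}
Let $\mu$ be $m$-nondegenerate, $k\leq m$ and $\a\in\Z$. The polynomial $g_\a:=\kappa_k(\a,\cdot)/\sqrt{\kappa_k(\a)}$ satisfies $\int g_\a^2\,d\mu=1$ and
\[p(\a)^2\,\leq\,\frac{\kappa_m(\a)}{\kappa_k(\a)}\int p^2g_\a^2\,d\mu\qquad\forall\,p\in\PP_{m-k}.\]
In particular, if $\mu$ has finite support $\X$ and $\kappa_m\leq A\kappa_k$ on $\Z$, then $\|p\|_\Z\leq\sqrt A\,\|p\|_\X$ for all $p\in\PP_{m-k}$.
\end{lem}
\begin{proof}
Orthonormality gives $\int g_\a^2d\mu=1$. Now apply (\ref{extremal}) to $pg_\a\in\PP_m$ and use $g_\a(\a)^2=\kappa_k(\a)$.
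\end{proof}

\subsection*{Chebyshev polynomials}
Let $T_j$ be the Chebyshev polynomial of degree $j\geq1$. For $0\leq\eta<1$ put $U_{j,\eta}(t):=T_j\big((1+\eta-2t)/(1-\eta)\big)$. This polynomial decreases on $[0,\eta]$, and
\begin{equation}\label{cheb}
|U_{j,\eta}|\leq1\ \mbox{ on }[\eta,1],\qquad U_{j,\eta}(0)=\cosh(2j\artanh\sqrt\eta)\geq\cosh(2j\sqrt\eta).
\end{equation}
We shall also use $2^{n/2}\leq(\cosh1)^n\leq\cosh n$.

\subsection*{Interpolating sets}
A finite set $\X\subset\R^n$ is \emph{$r$-interpolating} if for each $\a\in\X$ some polynomial in $\R[\x]_r$ equals $1$ at $\a$ and vanishes on $\X\setminus\{\a\}$. Equivalently, the evaluations at the points of $\X$ are linearly independent on $\R[\x]_r$. Such a subset of $\Z$ has at most $h(r)$ points.

\begin{lem}\label{lem-interp}
{\rm (a)} If $\mu$ is finitely supported and $r\in\N$, then some measure supported on an $r$-interpolating subset of $\supp\mu$ has the same moments as $\mu$ up to degree $r$.

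{\rm (b)} If $\X$ is $r$-interpolating and $\Y$ is $r'$-interpolating, then $\X\cup\Y$ is $(r+r'+1)$-interpolating.
\end{lem}
\begin{proof}
(a) This is Carath\'eodory's argument. Among the measures on $\supp\mu$ with these moments, take one with minimal support. If the evaluations at its atoms satisfied a linear relation, subtracting a suitable multiple of the relation would remove an atom.

(b) Let $L_\a$ ($\a\in\X$) and $L'_\b$ ($\b\in\Y$) be the polynomials given by the definition. For $\a\in\X\cap\Y$ use $L_\a L'_\a$. For $\a\in\X\setminus\Y$, choose an affine function $\ell$ that vanishes at $\a$ and at no point of $\Y$, and use $L_\a\cdot\big(1-\ell\sum_{\b\in\Y}L'_\b/\ell(\b)\big)$. The case $\a\in\Y\setminus\X$ is symmetric.
\end{proof}

\section{Optimal meshes on arbitrary sets}

In this section $\Z\subset\R^n$ is a nonempty bounded Borel set. We do not assume that $\Z$ is closed, because the non-compact case in \S\ref{sec-closed} needs this freedom.

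\subsection{A doubling inequality}

We begin with a weighted form of the classical bound on the growth of Hilbert functions.

\begin{lem}\label{lem-average}
Let $v_\alpha\geq0$ be given for $\alpha\in\N^n$ with $|\alpha|\leq m$. Assume that $v_\beta\leq v_\alpha$ whenever $\beta\geq\alpha$ coordinatewise. Then $S_r:=\sum_{|\alpha|\leq r}v_\alpha$ satisfies $S_m/N_m\leq S_k/N_k$ for all $k\leq m$.
\end{lem}
\begin{proof}
Let $r<m$. For $|\beta|\leq r+1$, monotonicity gives
\[(r+1)\,v_\beta\,\leq\,(r+1-|\beta|)\,v_\beta+\sum_{i:\,\beta_i>0}\beta_i\,v_{\beta-e_i}.\]
Sum over $\beta$. On the right, $v_\alpha$ has coefficient $0$ if $|\alpha|=r+1$. If $|\alpha|\leq r$ it has coefficient $(r+1-|\alpha|)+\sum_i(\alpha_i+1)=r+1+n$. Hence $(r+1)S_{r+1}\leq(r+1+n)S_r$. Since $N_{r+1}/N_r=(r+1+n)/(r+1)$, the result follows.
\end{proof}

\begin{thm}\label{th-doubling}
Let $0\leq k<m$ and $A>N_m/N_k$. Let $\mu_0$ be an $m$-nondegenerate measure on $\Z$. By adding finitely many atoms in $\Z$ to $\mu_0$, one obtains a measure whose kernels satisfy
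\begin{equation}\label{doubling}
\kappa_m(\x)\,\leq\,A\,\kappa_k(\x)\qquad\forall\,\x\in\Z.
\end{equation}
Moreover, $h(m)/h(k)\leq N_m/N_k$.
\end{thm}
\begin{proof}
After a dilation we may assume $\Z\subseteq[-1,1]^n$. Put $\theta:=N_m/N_k$. All measures $\mu$ in this proof are concentrated on $\Z$ and satisfy $\mu\geq\mu_0$, so they are $m$-nondegenerate.

{\it Step 1: factoring the moment determinants.}
Order $\N^n$ by degree and then lexicographically. This total order $\prec$ is compatible with addition. Let $E_r$ be the set of $\alpha$ with $|\alpha|\leq r$ such that $\x^\alpha$ is not, on $\Z$, a linear combination of the $\x^\beta$ with $\beta\prec\alpha$. The monomials indexed by $E_r$ form a basis of $\PP_r$. For $|\alpha|\leq m$ define
\[t_\alpha(\mu):=\min\Big\{\int(\x^\alpha-p)^2d\mu\ :\ p\in{\rm span}\{\x^\beta:\beta\prec\alpha\}\Big\}.\]
These numbers are $L^2$ versions of the Chebyshev constants of Zaharjuta \cite{zah}. By nondegeneracy, $t_\alpha(\mu)>0$ if and only if $\alpha\in E_m$. The Gram--Schmidt process gives
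\[D_r(\mu):=\det\Big(\int\x^{\alpha+\beta}d\mu\Big)_{\alpha,\beta\in E_r}=\prod_{\alpha\in E_r}t_\alpha(\mu),\qquad r\leq m.\]
If $p$ is admissible for $\alpha$, then $x_ip$ is admissible for $\alpha+e_i$. Since $|x_i|\leq1$ on $\Z$,
\begin{equation}\label{monotone}
t_{\alpha+e_i}(\mu)\,\leq\,t_\alpha(\mu),\qquad|\alpha|<m.
\end{equation}
In particular Lemma \ref{lem-average} applies to the indicator function of $E_m$, and gives $h(m)\leq\theta\,h(k)$.

{\it Step 2: a potential that is bounded above.}
Define
\[\Psi(\mu):=\log D_m(\mu)-\theta\log D_k(\mu),\qquad\tau:=\min_{\alpha\in E_m}t_\alpha(\mu_0)>0.\]
As $\mu\geq\mu_0$, we have $t_\alpha(\mu)\geq\tau$ for $\alpha\in E_m$. Put $v_\alpha:=\log\max(1,t_\alpha(\mu)/\tau)$. Then $v_\alpha=\log(t_\alpha(\mu)/\tau)$ on $E_m$ and $v_\alpha=0$ off $E_m$. By (\ref{monotone}), Lemma \ref{lem-average} applies to $v$. Therefore
\[\Psi(\mu)=S_m-\theta S_k+\big(h(m)-\theta h(k)\big)\log\tau\,\leq\,\big(h(m)-\theta h(k)\big)\log\tau.\]
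The right-hand side does not depend on $\mu$.

{\it Step 3: the greedy procedure.}
Put $u:=A/\theta-1>0$ and start from $\mu=\mu_0$. If (\ref{doubling}) fails at some $\a\in\Z$, replace $\mu$ with $\mu+w\,\delta_\a$, where $w:=u/\kappa_m(\a)$. This is a rank-one update of the moment matrices, so
\[D_r(\mu+w\,\delta_\a)=D_r(\mu)\,\big(1+w\,\kappa_r(\a)\big),\qquad r\leq m.\]
Since $\kappa_k(\a)/\kappa_m(\a)<1/A$, the potential increases by
\[\log(1+u)-\theta\log\Big(1+u\,\frac{\kappa_k(\a)}{\kappa_m(\a)}\Big)\,\geq\,\log(1+u)-\frac{u}{1+u}\,>\,0.\]
This lower bound is the same at every step. By Step 2 the procedure stops after finitely many steps, and then (\ref{doubling}) holds.
\end{proof}

The threshold $N_m/N_k$ cannot be lowered when $\Z$ has nonempty interior. Indeed, integrating (\ref{doubling}) then gives $N_m\leq AN_k$.

\subsection{Meshes}

\begin{thm}\label{th-mesh}
For every $k\geq1$ there is a $4k$-interpolating set $\X\subseteq\Z$, hence with at most $h(4k)\leq\binom{n+4k}{n}$ points, that has the following properties.

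{\rm (a)} $\|p\|_\Z\leq2^{n/2}\,\|p\|_\X$ for all $p\in\R[\x]_k$.

{\rm (b)} For all $d\geq1$ and all $f\in\R[\x]_d$,
\[\min_\X f-\inf_\Z f\,\leq\,\Big(\frac{nd}{k}\Big)^2\osc_\Z f.\]
\end{thm}
\begin{proof}
We have $N_{2k}/N_k=\prod_{i=1}^n\frac{2k+i}{k+i}<2^n$. Apply Theorem \ref{th-doubling} with $m=2k$, $A=2^n$ and a finitely supported $\mu_0$. Then apply Lemma \ref{lem-interp}(a) with $r=4k$ to the resulting measure. This changes neither $\kappa_k$ nor $\kappa_{2k}$. If $\X$ is the support of the new measure, (a) follows from Lemma \ref{lem-local}.

For (b) we may assume $d\leq k$, $\inf_\Z f=0$ and $\sup_\Z f=1$. Let $\eta:=\min_\X f$. Applying (a) to $1-f$ shows that $\eta<1$. Put $j:=\lfloor k/d\rfloor\geq k/(2d)$. The polynomial $U_{j,\eta}(f)$ has degree at most $k$ and is bounded by $1$ on $\X$, so it is bounded by $2^{n/2}$ on $\Z$. As $f$ takes values arbitrarily close to $0$ on $\Z$, (\ref{cheb}) gives $\cosh(2j\sqrt\eta)\leq2^{n/2}\leq\cosh n$. Hence $\sqrt\eta\leq n/(2j)\leq nd/k$.
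\end{proof}

Thus every compact set has optimal meshes. Two choices of $k$ make the dependence on the dimension explicit, through the bound $N_r\leq(e(1+r/n))^n$. With $k=nr$, and (a) applied to $p^n$, we get $(14r)^n$ points that control the uniform norm in degree $r$ within a factor $\sqrt2$. With $k=\lceil nd/\sqrt\eps\rceil$ and $0<\eps\leq1$, we get $(25d/\sqrt\eps)^n$ points on which every polynomial of degree at most $d$ comes within $\eps\osc_\Z f$ of its infimum.

A set that controls the uniform norm in degree $r$ has at least $h(r)$ points. We can come arbitrarily close to this number. We use the following theorem of Batson, Spielman and Srivastava \cite[Theorem 3.1]{bss}, stated here for measures. Let $b>1$, let $\mu$ be finitely supported, and let $V$ be a space of real functions of dimension at most $N$. Then there is a measure $\nu$ on at most $\lceil bN\rceil$ points of $\supp\mu$ such that
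\begin{equation}\label{bss}
\int p^2d\mu\leq\int p^2d\nu\leq\Gamma\int p^2d\mu\quad\forall p\in V,\qquad\Gamma:=\Big(\frac{\sqrt b+1}{\sqrt b-1}\Big)^2.
\end{equation}

\begin{thm}\label{th-min}
For every $r\geq1$ and $0<\eps\leq1$ there is a set $\X\subseteq\Z$ with $|\X|\leq\lceil(1+\eps)\,h(r)\rceil$ such that
\[\|p\|_\Z\,\leq\,\frac{10}{\eps}\Big(\frac{5n}{\eps}\Big)^{n/2}\|p\|_\X\qquad\forall\,p\in\R[\x]_r.\]
\end{thm}
\begin{proof}
Put $k:=\lfloor\eps r/(4n)\rfloor$, $m:=r+k$ and $A:=(5n/\eps)^n$. Then $N_m/N_k\leq(1+r/(k+1))^n<A$. Theorem \ref{th-doubling} gives a finitely supported $\mu$ that satisfies (\ref{doubling}). Let $\nu$ be given by (\ref{bss}) with $V=\PP_m$ and $b=1+\eps/2$, so that $\sqrt\Gamma\leq10/\eps$. By (\ref{extremal}),
\[\kappa_m^\nu\leq\kappa_m^\mu\leq A\,\kappa_k^\mu\leq A\,\Gamma\,\kappa_k^\nu\qquad\mbox{on }\Z,\]
where the superscript indicates the measure. Lemma \ref{lem-local} gives the required inequality for $\X:=\supp\nu$. Finally, the last assertion of Theorem \ref{th-doubling} gives $h(m)\leq h(r)N_m/N_r\leq e^{\eps/4}h(r)$, and $(1+\eps/2)e^{\eps/4}\leq1+\eps$.
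\end{proof}

One cannot take $\eps=0$, even on an interval, because Lebesgue constants of interpolation are unbounded by Faber's theorem.

\begin{rem}
Let $\Z\subset\mathbb{C}^n$ be bounded and consider holomorphic polynomials. Lemma \ref{lem-local} and Theorem \ref{th-doubling} hold with the same proofs, using $|p|^2$ and Hermitian moment matrices. Apply (\ref{bss}) to $V=\{{\rm Re}\,p:p\in\PP_m\}$, whose real dimension is at most $2h(m)$, and use $|p|^2=({\rm Re}\,p)^2+({\rm Re}\,ip)^2$. This gives Theorem \ref{th-min} with $\lceil2(1+\eps)h(r)\rceil$ points. So every compact subset of $\mathbb{C}^n$ has optimal meshes as well.
\end{rem}

\begin{rem}
Let $\mu$ be the measure on $\X$ from the proof of Theorem \ref{th-mesh}. For a bounded function $g$ on $\Z$ put
\[Lg(\x):=\frac1{\kappa_k(\x)}\int g(\b)\,\kappa_{2k}(\x,\b)\,\kappa_k(\x,\b)\,d\mu(\b).\]
The linear operator $L$ uses only the values of $g$ on $\X$ and fixes $\PP_k$. By the Cauchy--Schwarz inequality its norm is at most $2^{n/2}$. Hence the rational function $Lg$ satisfies $\|g-Lg\|_\Z\leq(1+2^{n/2})\min_{p\in\PP_k}\|g-p\|_\Z$.
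\end{rem}

\section{Application to polynomial optimization}

From now on $\K\subseteq\R^n$ is nonempty and closed, $f^*:=\inf_\K f$, and $\lambda_r$ is the bound (\ref{lambda}).

\subsection{The compact case}

We first bound the error of an arbitrary reference measure by the growth of its kernel at a minimizer.

\begin{prop}\label{prop-any}
Let $\K$ be compact and $\supp\mu=\K$. Let $f\in\R[\x]_d$ attain its minimum at $\a\in\K$. If $j\geq1$, $k\geq0$ and $r\geq k+jd$, then
\[\lambda_r-f^*\,\leq\,\frac{\osc_\K f}{4j^2}\,\arccosh^2\sqrt{\kappa_r(\a)/\kappa_k(\a)}.\]
\end{prop}
\begin{proof}
We may assume $f^*=0$ and $\max_\K f=1$. Then $\eta:=\lambda_r\leq\lambda_0<1$. Let $F$ be the operator on $\PP_r\subset L^2(\mu)$ that multiplies by $f$ and projects orthogonally back to $\PP_r$. It is symmetric, and by (\ref{lambda}) its spectrum lies in $[\eta,1]$. Let $g_\a\in\PP_k$ be as in Lemma \ref{lem-local}, with $m=r$. For $i\leq j$ we have $f^ig_\a\in\PP_r$, and so $F^ig_\a=f^ig_\a$. Therefore $U_{j,\eta}(f)\,g_\a=U_{j,\eta}(F)\,g_\a$, which has $L^2(\mu)$ norm at most $1$. Lemma \ref{lem-local} with $p=U_{j,\eta}(f)$ gives $U_{j,\eta}(0)^2\leq\kappa_r(\a)/\kappa_k(\a)$. Now use (\ref{cheb}).
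\end{proof}

At a prescribed level, a bounded reweighting of any measure is enough.

\begin{cor}\label{cor-level}
Let $\K$ be compact, $\supp\varphi=\K$ and $k\geq1$. There is a bounded Borel function $w\geq1$ such that, for $d\mu=w\,d\varphi$,
\[\lambda_{2k}-f^*\,\leq\,(nd/k)^2\osc_\K f\qquad\forall\,d\geq1,\ \forall f\in\R[\x]_d.\]
\end{cor}
\begin{proof}
Apply Theorem \ref{th-doubling} with $\mu_0=\varphi$, $m=2k$ and $N_{2k}/N_k<A<2^n$. Replace each added Dirac mass $\delta_\a$ with the normalized restriction of $\varphi$ to $\B(\a,\rho)$. As $\rho\to0$ the moment matrices converge, so the kernels converge uniformly on $\K$. Hence $\kappa_{2k}\leq2^n\kappa_k$ on $\K$ for small $\rho$. If $d\leq k$, apply Proposition \ref{prop-any} with $r=2k$ and $j=\lfloor k/d\rfloor$. If $d>k$ the bound is trivial.
\end{proof}

The hierarchy of \cite{las} uses one measure for all levels. To build such a measure we exploit the fact that our meshes are interpolating.

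\begin{lem}\label{lem-weights}
Let $\Y_0\subseteq\Y_1\subseteq\cdots$ be nonempty finite subsets of $\K$ whose union is dense in $\K$. Assume that $\Y_i$ is $r_i$-interpolating. Then there is a probability measure $\mu$ with $\supp\mu=\K$ and $\int e^{\|\x\|^2}d\mu<\infty$ such that
\begin{equation}\label{key}
\lambda_r(f)\,\leq\,f(\b)+\frac{4^{-i}}5\,\sup_{\x\in\K}\frac{|f(\x)-f(\b)|}{\langle\x\rangle^{2^i}}
\end{equation}
for all $f\in\R[\x]$, $i\geq0$, $\b\in\Y_i$ and $r\geq r_i$.
\end{lem}
\begin{proof}
For $\b\in\Y_i$ let $q_{i,\b}\in\R[\x]_{r_i}$ equal $1$ at $\b$ and vanish on $\Y_i\setminus\{\b\}$. Put $\Delta_0:=\Y_0$ and $\Delta_j:=\Y_j\setminus\Y_{j-1}$. We define $\nu:=\sum_jw_j\sum_{\x\in\Delta_j}\delta_\x$, choosing the weights $w_j>0$ one after another. Take $w_j$ so small that $w_j\sum_{\x\in\Delta_j}e^{\|\x\|^2}\leq2^{-j}$ and
\[w_j\sum_{\x\in\Delta_j}\langle\x\rangle^{2^i}q_{i,\b}(\x)^2\,\leq\,2^{-j}\,\frac{4^{-i}}5\,\nu(\{\b\})\qquad\mbox{for all }i<j,\ \b\in\Y_i.\]
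These are finitely many conditions, and their right-hand sides involve only earlier weights. Summing over $j>i$ gives
\[\int_{\x\neq\b}\langle\x\rangle^{2^i}q_{i,\b}^2\,d\nu\,\leq\,\frac{4^{-i}}5\,\nu(\{\b\})\,\leq\,\frac{4^{-i}}5\int q_{i,\b}^2\,d\nu.\]
Let $\mu:=\nu/\nu(\K)$. Using a multiple of $q_{i,\b}$ in (\ref{lambda}), for the polynomial $f-f(\b)$, gives (\ref{key}).
\end{proof}

\begin{thm}\label{th-compact}
Every nonempty compact set $\K\subset\R^n$ carries a probability measure $\mu$ with $\supp\mu=\K$ such that, for all $r,d\geq1$ and all $f\in\R[\x]_d$,
\begin{equation}\label{main}
0\,\leq\,\lambda_r-f^*\,\leq\,\Big(\frac{20\,n\,d}{r}\Big)^2\osc_\K f.
\end{equation}
\end{thm}
\begin{proof}
Let $\X_k$ be the set given by Theorem \ref{th-mesh} for $\Z=\K$, and put $\Y_i:=\X_1\cup\X_2\cup\X_4\cup\cdots\cup\X_{2^i}$. By Lemma \ref{lem-interp}(b), $\Y_i$ is $r_i$-interpolating with $r_i:=9\cdot2^i$, because
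\begin{equation}\label{sumdeg}
\sum_{l=0}^i(4\cdot2^l+1)\,\leq\,9\cdot2^i.
\end{equation}
Theorem \ref{th-mesh}(b), applied to $\|\x-\a\|^2$ for $\a\in\K$, shows that $\bigcup_i\Y_i$ is dense in $\K$. Let $\mu$ be given by Lemma \ref{lem-weights}.

If $r<9$ then (\ref{main}) is trivial. Otherwise choose $i$ with $9k\leq r<18k$, where $k=2^i$. Let $\b$ minimize $f$ on $\X_k$. By (\ref{key}) and Theorem \ref{th-mesh}(b),
\[\lambda_r-f^*\,\leq\,\Big(\frac{n^2d^2}{k^2}+\frac1{5k^2}\Big)\osc_\K f\,\leq\,\frac65\Big(\frac{18nd}r\Big)^2\osc_\K f,\]
and $\frac65\cdot18^2<20^2$.
\end{proof}

Since the constant is explicit, the same eigenvalue problem also gives \emph{lower} bounds, on sets that need not be semi-algebraic.

\begin{cor}\label{cor-enclosure}
Let $\mu$ be as in Theorem \ref{th-compact}, $f\in\R[\x]_d$ and $\eta:=(20nd/r)^2<1/2$. Let $\Lambda_r:=-\lambda_r(-f)$ be the largest generalized eigenvalue. Then
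\[\lambda_r-\frac{\eta}{1-2\eta}\,(\Lambda_r-\lambda_r)\,\leq\,f^*\,\leq\,\lambda_r.\]
If $f^*>0$, the left-hand side is positive as soon as $r\geq40\,nd\,\sqrt{\|f\|_\K/f^*}$.
\end{cor}
\begin{proof}
Applying (\ref{main}) to $f$ and $-f$ gives $(1-2\eta)\osc_\K f\leq\Lambda_r-\lambda_r\leq\osc_\K f$. Together with (\ref{main}) this proves the first claim. For the second, $\eta\leq f^*/(4\|f\|_\K)\leq1/4$, so the left-hand side is at least $f^*-2\eta\|f\|_\K\geq f^*/2$.
\end{proof}

\subsection{The non-compact case}\label{sec-closed}

For $f\in\R[\x]_d$ put $\|f\|_d:=\sup_{\x\in\K}|f(\x)|/\langle\x\rangle^d$, which is finite.

\begin{thm}\label{th-closed}
Every nonempty closed set $\K\subseteq\R^n$ carries a probability measure $\mu$ with $\supp\mu=\K$ and $\int e^{\|\x\|^2}d\mu<\infty$ that has the following properties.

{\rm (a)} For every polynomial $f$ we have $\lambda_r\downarrow f^*$. If $f$ attains its infimum on $\K$, then $\lambda_r-f^*=O(1/r^2)$.

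{\rm (b)} For all $r\geq1$, all even $d\geq2$ and all $f\in\cc_d^r(\K)$,
\[f+\Big(\frac{28\,n(n+1)\,d}{r}\Big)^2\|f\|_d\,(1+\|\x\|^2)^{d/2}\ \in\ \cc_d(\K).\]
\end{thm}

The proof applies Theorem \ref{th-mesh} in the $n+1$ standard charts of projective space and is given in \S\ref{appendix}. The integrability condition shows that $\mu$ belongs to the class of measures allowed in \cite{las}.

\subsection{Sharpness}

\begin{thm}\label{th-lower}
{\rm (a)} Let $\K=\B(0,1)\subset\R^n$ and let $\mu$ be any measure with support $\K$. For all $r\geq1$ and $d\geq2$ there is a nonconstant $f\in\R[\x]_d$ with
\[\lambda_r-f^*\,\geq\,2^{-14}\min\{1,(nd/r)^2\}\,\osc_\K f.\]

{\rm (b)} Let $\K$ be closed with positive volume, and let $\mu$ be any measure with support $\K$. For Lebesgue-almost every $\a\in\K$, the polynomial $f=\|\x-\a\|^2$ satisfies $\limsup_{r}r^2(\lambda_r-f^*)>0$.
\end{thm}
\begin{proof}
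Put $d\sigma_r:=\kappa_r\,d\mu$. By (\ref{extremal}), $\sigma_r$ has mass $N_r$, and $q^2d\mu\leq d\sigma_r$ for every $q$ that is feasible in (\ref{lambda}). By Fubini's theorem,
\begin{equation}\label{fubini}
\int_{\R^n}\sigma_r(\B(\a,\rho))\,d\a\,=\,N_r\,\rho^n\vol\B(0,1).
\end{equation}

(a) Take $\rho:=(2N_r)^{-1/n}\geq n/(2e(n+r))$. By (\ref{fubini}) there is $\a\in\K$ with $\sigma_r(\B(\a,\rho))\leq1/2$. Put $j:=\lfloor d/2\rfloor\geq d/3$, $U:=U_{j,\rho^2/4}$, and
\[f(\x):=\frac12\Big(1-\frac{U(\|\x-\a\|^2/4)}{U(0)}\Big).\]
Then $0\leq f\leq1$ on $\K$ and $f(\a)=0$. By (\ref{cheb}), on $\K\setminus\B(\a,\rho)$ we have
\[f\geq\frac12\Big(1-\frac1{\cosh j\rho}\Big)\geq\frac16\min\{1,j^2\rho^2\}.\]
Every feasible $q^2d\mu$ gives mass at least $1/2$ to this set, so $\lambda_r\geq\frac1{12}\min\{1,j^2\rho^2\}$. Considering the cases $r\geq n$ and $r<n$ gives $j\rho\geq\frac1{12e}\min\{1,nd/r\}$. Finally, $12\,(12e)^2<2^{14}$.

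(b) Fix $\delta>0$ and let $G_r$ be the set of $\a\in\K$ with $\lambda_r(\|\x-\a\|^2)\leq\delta^2/(2r^2)$. For $\a\in G_r$, Markov's inequality for the optimal $q^2d\mu$ gives $\sigma_r(\B(\a,\delta/r))\geq1/2$. By (\ref{fubini}) and $N_r\leq(2r)^n$, we get $\vol G_r\leq2(2\delta)^n\vol\B(0,1)$. A point $\a$ for which $r^2\lambda_r\to0$ belongs to $G_r$ for all large $r$. By Fatou's lemma, the set of such points obeys the same volume bound. Now let $\delta\to0$.
\end{proof}

Since $\lambda_r-f^*\leq\osc_\K f$ always holds, Theorems \ref{th-compact} and \ref{th-lower}(a) determine the minimax error of the hierarchy. For all $n,r\geq1$ and $d\geq2$,
\[\sup_{\K\subset\R^n\ {\rm compact}}\ \ \inf_{\supp\mu=\K}\ \ \sup_{f\in\R[\x]_d}\ \frac{\lambda_r-f^*}{\osc_\K f}\ \asymp\ \min\Big\{1,\Big(\frac{nd}r\Big)^2\Big\},\]
with absolute constants. Here the ratio is read as $0$ when $f$ is constant on $\K$.

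\subsection{Examples}

\begin{ex}
Let $\K=[-1,1]$, $k=1$ and $m=2$, so that $N_m/N_k=3/2$. For Simpson's measure $\frac16(\delta_{-1}+4\delta_0+\delta_1)$ one finds $\kappa_1=1+3x^2$ and $\kappa_2=\kappa_1+\frac92(x^2-\frac13)^2$. Hence
\[\tfrac32\,\kappa_1-\kappa_2\,=\,\tfrac92\,x^2(1-x^2)\,\geq\,0\quad\mbox{on }\K.\]
So (\ref{doubling}) holds with the smallest possible constant, and equality holds exactly on the support.
\end{ex}

\begin{ex}
The choice of the measure can change the rate drastically. Let $\K$ be the closure of the cusp $\{0<x_1\leq1,\ 0\leq x_2\leq\exp(-e^{1/x_1})\}$, and let $f=x_1$. Take first the Lebesgue measure. The set $\K$ contains a square, and expanding in Legendre polynomials on this square gives $\|q\|_\K^2\leq C^{r+1}\int_\K q^2d\x$ for all $q\in\R[\x]_r$, with a constant $C$. The part of $\K$ where $x_1\leq t$ has area at most $\exp(-e^{1/t})$. So $\lambda_r\geq t/2$ whenever $0<t\leq1$ and $C^{r+1}\exp(-e^{1/t})\leq1/2$. Thus $\lambda_r\geq c/\log r$ for large $r$, with $c>0$. With the measure of Theorem \ref{th-compact}, $\lambda_r\leq1600/r^2$ for all $r$.
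\end{ex}

\subsection{Discussion}

The measures of Theorems \ref{th-compact} and \ref{th-closed} depend only on $\K$, but they are atomic and their weights may decrease very quickly. These theorems identify what the hierarchy can achieve, and they make no claim about numerical conditioning. Each greedy step has to find a point of $\K$ at which the polynomial $\kappa_m-A\kappa_k$ is positive. This can itself be a hard problem, although it does not involve the objective $f$.

Corollary \ref{cor-level} provides a bounded density with respect to any given measure, but the density depends on the level. We do not know whether every compact set with dense interior carries a single absolutely continuous measure that satisfies (\ref{main}) up to a constant.

\section{Conclusion}

The logarithmic loss in earlier results for general sets arises from comparing the uniform norm with an $L^2$ norm, which costs a power of the degree. Comparing the Christoffel functions of two proportional degrees costs only a constant, and a suitable measure makes this comparison valid at all points of any bounded set. As a result, every compact set has optimal polynomial meshes. Moreover, with a well-chosen reference measure, the hierarchy of \cite{las} converges on every compact set at the best rate available on the ball, and keeps the rate $O(1/r^2)$ on every closed set when the minimum is attained.

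\section{Appendix}\label{appendix}
\subsection*{Proof of Theorem \ref{th-closed}}
\begin{proof}
Put $x_0:=1$. For $0\leq l\leq n$ let $\K_l:=\{\x\in\K:|x_l|=\langle\x\rangle\}$. These closed sets cover $\K$, and we discard the empty ones. The map
\[\pi_l:\K_l\to[-1,1]^n,\qquad\pi_l(\x):=(x_j/x_l)_{0\leq j\leq n,\ j\neq l},\]
is continuous and injective, so its image $\Z_l$ is a bounded Borel set. For each $r$, the rule $p\mapsto x_l^r\,p(\pi_l(\x))$ defines a linear bijection of $\R[\x]_r$ onto itself. This has two consequences. First, the preimage of an $r$-interpolating subset of $\Z_l$ is $r$-interpolating. Second, if $d$ is even and $f\in\R[\x]_d$, then $f/\langle\x\rangle^d=p\circ\pi_l$ on $\K_l$ for some $p\in\R[\x]_d$, and $\osc_{\Z_l}p\leq2\|f\|_d$.

Apply Theorem \ref{th-mesh} to each $\Z_l$ with $k=1,2,4,\ldots,2^i$, and let $\Y_i\subseteq\K$ be the union of the preimages of all these sets. By Lemma \ref{lem-interp}(b) and (\ref{sumdeg}), $\Y_i$ is $r_i$-interpolating with $r_i:=9(n+1)2^i$. By Theorem \ref{th-mesh}(b), for even $d\geq2$ and $f\in\R[\x]_d$,
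\begin{equation}\label{proj}
\min_{\b\in\Y_i}\frac{f(\b)}{\langle\b\rangle^d}\,\leq\,\inf_{\x\in\K}\frac{f(\x)}{\langle\x\rangle^d}+2\,\frac{n^2d^2}{4^i}\,\|f\|_d.
\end{equation}

Suppose that $f$ attains its infimum at $\a\in\K$, and choose an even $d\geq\max(2,\deg f)$. The polynomial
\[g:=f-f^*+\|\x-\a\|^2\,(1+\|\x\|^2)^{d/2-1}\]
is nonnegative on $\K$ and vanishes at $\a$. By (\ref{proj}) there are $\b_i\in\Y_i$ with $g(\b_i)\leq C4^{-i}\langle\b_i\rangle^d$, where $C$ does not depend on $i$. Since $1+\|\x\|^2\geq\langle\x\rangle^2$, it follows that
\[\|\b_i-\a\|\leq\sqrt C\,2^{-i}\langle\b_i\rangle\leq\sqrt C\,2^{-i}\big(\langle\a\rangle+\|\b_i-\a\|\big).\]
Therefore
\begin{equation}\label{near}
\b_i\to\a\qquad\mbox{and}\qquad f(\b_i)-f^*\leq g(\b_i)=O(4^{-i}).
\end{equation}
The case $f=0$, in which every $\a\in\K$ is a minimizer, shows that $\bigcup_i\Y_i$ is dense in $\K$. Let $\mu$ be the measure given by Lemma \ref{lem-weights}. If $f\in\R[\x]_d$ and $d\leq2^i$, then (\ref{key}) gives
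\begin{equation}\label{key2}
\lambda_r(f)\,\leq\,f(\b)+\tfrac25\,4^{-i}\,\|f\|_d\,\langle\b\rangle^d\qquad\forall\,\b\in\Y_i,\ r\geq r_i.
\end{equation}

(a) Fix $\b\in\bigcup_i\Y_i$ and let $i\to\infty$ in (\ref{key2}). This gives $\lim_r\lambda_r\leq f(\b)$, so $\lambda_r\downarrow f^*$ by density. If the infimum is attained, (\ref{near}) and (\ref{key2}) give $\lambda_{r_i}-f^*=O(4^{-i})$. As $\lambda_r$ is nonincreasing and $r_{i+1}=2r_i$, we obtain $\lambda_r-f^*=O(1/r^2)$.

(b) Put $\eta:=(28n(n+1)d/r)^2$. Since $\langle\x\rangle^d\leq(1+\|\x\|^2)^{d/2}$, it suffices to prove that $f\geq-\eta\|f\|_d\langle\x\rangle^d$ on $\K$. This is trivial if $\eta\geq1$. Otherwise $r>r_0$, and we choose $i$ with $r_i\leq r<2r_i$. Then $2^i>r/(18(n+1))>d$. As $f\in\cc_d^r(\K)$ means $\lambda_r(f)\geq0$, (\ref{key2}) gives $f(\b)/\langle\b\rangle^d\geq-\frac25\,4^{-i}\|f\|_d$ for all $\b\in\Y_i$. By (\ref{proj}),
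\[\inf_{\x\in\K}\frac{f(\x)}{\langle\x\rangle^d}\,\geq\,-\frac{12}5\,\frac{n^2d^2}{4^i}\,\|f\|_d\,\geq\,-\frac{12}5\Big(\frac{18\,n(n+1)\,d}r\Big)^2\|f\|_d.\]
Since $\frac{12}5\cdot18^2<28^2$, the proof is complete.
\end{proof}

\end{document}
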